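\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Classification of Entire Solutions]{Classification of Entire Solutions of the Fisher-KPP Equation on the Half Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all entire solutions of $u_t=u_{xx}+f(u)$ on the half line with Dirichlet boundary condition. Here $0<f(u)\le f'(0)u$, and $f$ satisfies a Dini condition at $0$ but need not be concave. (1) Apart from the positive stationary solution, the entire solutions correspond one-to-one to the finite measures on $[0,1]$. The two types found by Lou, Lu and Morita are the Dirac masses. (2) The analogous classification holds in the half space and in the whole space of any dimension. It gives the Hamel--Nadirashvili conjecture without concavity, and it describes all traveling waves in the half space.
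\end{abstract}

\maketitle

\section{Introduction}
We study the reaction-diffusion problem
\begin{equation}\label{p}
u_t=u_{xx}+f(u)\quad (x>0,\ t\in\R),\qquad u(0,t)=0\quad (t\in\R),
\end{equation}
where $f\in C^1([0,1])$ is of Fisher-KPP type:
\begin{equation}\label{KPP}
f(0)=f(1)=0,\quad f'(1)<0,\quad f'(0)=1,\quad 0<f(u)\le u\ \mbox{ for } u\in(0,1).
\end{equation}
The value $f'(0)=1$ is only a normalization. An \emph{entire solution} is a classical solution defined for all $t\in\R$ with values in $[0,1]$. The problem has one positive stationary solution $V(x)$, which increases from $0$ to $1$. On the whole line the equation has, for each $c\ge2$, an increasing traveling wave $\phi^c(x+ct)$ from $0$ to $1$, and it has the homogeneous solution $\eta(t)\in(0,1)$ with $\eta'=f(\eta)$. These are unique up to translation.

Hamel and Nadirashvili \cite{HN1,HN2} built entire solutions in $\R^N$ by mixing such waves. For concave $f\in C^2$ they conjectured that their family is dense among all entire solutions. This was recently proved by Guo, Wang and Zhou \cite{GWZ}, who also represent the critical and subcritical parts of a solution by measures. Their argument uses concavity. In the half space, Berestycki, Graham, Kim and Mallein \cite{BGKM} proved that the traveling wave of minimal speed is unique, for nonlinearities coming from branching Brownian motion. They raised the problems of classifying all waves and of treating all $f$ with $f(u)\le f'(0)u$.

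For \eqref{p}, Lou, Lu and Morita \cite{LLM} constructed two types of entire solutions. If $f'\le f'(0)$, there is a solution $\U^c$ lying below a translate of $\phi^c(x+ct)$ and approaching it as $t\to-\infty$. If $f\in C^2$ is concave, there is also a solution $\U$ which is concave in $x$ and resembles $\eta$ as $t\to-\infty$. They suggested that $0$, $V$, $\U^c$, $\U$ and their time translates might be all the entire solutions.

We show that there are many more, and we find all of them. Put
$$
g(u):=1-\frac{f(u)}{u},\quad g(0):=0,\qquad \omega(z):=\sup_{0<u\le e^{-z}}g(u)\quad (z\ge0),
$$
and assume that
\begin{equation}\label{Dini}
\int_0^\infty z\,\omega(z)\,dz<\infty.
\end{equation}
This holds if $f$ is $C^{1,\alpha}$ near $0$, or if $g(u)=O(|\log u|^{-k})$ with $k>2$. We write $\M(\Lambda)$ for the finite nonnegative Borel measures on a compact set $\Lambda$, with the weak topology, and $|\nu|$ for the total mass. Entire solutions carry the topology of locally uniform convergence.

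\begin{thm}\label{thm:I}
Assume \eqref{KPP} and \eqref{Dini}. For every entire solution $u\not\equiv V$ of \eqref{p}, the measures
\begin{equation}\label{trace1}
2\sqrt{s/\pi}\;\xi(1-\xi^2)\,e^{s(1-\xi^2)}\,u(2s\xi,-s)\,d\xi,\qquad 0\le\xi\le1,
\end{equation}
converge as $s\to\infty$ to a measure $\nu[u]\in\M([0,1])$, the \emph{trace} of $u$. Moreover:
\begin{itemize}
\item[(i)] $u\mapsto\nu[u]$ is a homeomorphism from the set of entire solutions other than $V$ onto $\M([0,1])$. Its inverse $\nu\mapsto u_\nu$ satisfies $u_0\equiv0$, and $u_\nu\to V$ as $|\nu|\to\infty$;
\item[(ii)] $u_{\nu_1}\le u_{\nu_2}$ if and only if $\nu_1\le\nu_2$;
\item[(iii)] the trace of $u_\nu(\cdot,\cdot+T)$ is $e^{(1+\xi^2)T}\nu$.
\end{itemize}
\end{thm}

The behavior of $u_\nu$ can be read from $\nu$ through the function
$$
H(x,t):=\int_{[0,1]}e^{(1+r^2)t}\,\frac{\sinh rx}{r}\,d\nu(r),
$$
where the quotient means $x$ at $r=0$.

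\begin{thm}\label{thm:II}
Assume \eqref{KPP} and \eqref{Dini}. Let $\nu\ne0$, $u=u_\nu$, $\lambda=\max\supp\nu$ and $c=\lambda+1/\lambda\in[2,\infty]$.
\begin{itemize}
\item[(i)] $u_t>0$ and $u_x>0$ for $x>0$, $u(\infty,t)\equiv1$, and $u(\cdot,t)\to V$ uniformly as $t\to\infty$.
\item[(ii)] Put $\Phi_\lambda(m):=\phi^c(\lambda^{-1}\log m+\theta_\lambda)$ if $\lambda>0$, and $\Phi_0(m):=\eta(\log m+\theta_0)$. For a constant $\theta_\lambda$ depending only on $f$ and $\lambda$,
\begin{equation}\label{past}
\sup_{x>0}|u(x,t)-\Phi_\lambda(H(x,t))|\to0\quad\mbox{as }t\to-\infty.
\end{equation}
The velocity of each level set of $u$ tends to $-c$ as $t\to-\infty$.
\item[(iii)] The solutions $\U^c$ of \cite{LLM} have as traces the positive multiples of $\delta_\lambda$. If $u$ is concave in $x$, in particular if $u=\U$, then $\nu$ is a multiple of $\delta_0$.
\end{itemize}
\end{thm}

Thus the solutions of \cite{LLM} are the Dirac masses in an infinite-dimensional family. The solution $\U$ is unique up to time translation, and its counterpart $u_{\delta_0}$ exists without concavity. By \eqref{past}, it is uniformly close to $\eta(t+\log x+\theta_0)$ as $t\to-\infty$, so its level sets are asymptotic to multiples of $e^{-t}$.

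The proof works in any dimension. Let $\Omega$ be $\R^N$ or $\R^N_+=\{x_N>0\}$, $N\ge1$, and consider
\begin{equation}\label{pN}
u_t=\Delta u+f(u)\ \mbox{ in }\Omega\times\R,\qquad u=0\ \mbox{ on }\partial\Omega\times\R.
\end{equation}
Put $V\equiv1$, $j(\xi)=1$ if $\Omega=\R^N$, and $V=V(x_N)$, $j(\xi)=2\xi_N$ if $\Omega=\R^N_+$. Let $\Lambda:=\{\xi\in\overline\Omega:|\xi|\le1\}$.

\begin{thm}\label{thm:III}
Assume \eqref{KPP} and \eqref{Dini}. Theorem \ref{thm:I} holds for \eqref{pN}, with $\Lambda$ in place of $[0,1]$, $|\xi|^2$ in place of $\xi^2$, and
\begin{equation}\label{traceN}
\nu[u]:=\lim_{s\to\infty}(s/\pi)^{N/2}j(\xi)(1-|\xi|^2)\,e^{s(1-|\xi|^2)}\,u(2s\xi,-s)\,d\xi .
\end{equation}
If $\Omega+x_0=\Omega$, the trace of $u_\nu(\cdot+x_0,\cdot)$ is $e^{\xi\cdot x_0}\nu$.
\end{thm}

\begin{cor}\label{cor}
Assume \eqref{KPP} and \eqref{Dini}.
\begin{itemize}
\item[(i)] Let $\Omega=\R^N$. The solutions $u_{m\delta_\xi}$, $m>0$, are the planar waves and the homogeneous solutions. For finitely many distinct $\xi_i$, the solution with trace $\sum m_i\delta_{\xi_i}$ is the smallest entire solution above all $u_{m_i\delta_{\xi_i}}$. These finite superpositions are dense among all entire solutions.
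\item[(ii)] Let $\Omega=\R^N_+$, $N\ge2$. The traveling waves $\Psi(x+cte_1)$ other than $0$ and $V$ are exactly the $u_\nu$ with $\nu\neq0$ carried by $\{\xi\in\Lambda:1+|\xi|^2=c\,\xi_1\}$. In particular, the wave of speed $2$ is unique up to translation.
\end{itemize}
\end{cor}

Part (i) extends the closure theorem of \cite{GWZ} to nonconcave $f$, and part (ii) answers the two questions from \cite{BGKM} under \eqref{Dini}. Condition \eqref{Dini} is not assumed in the construction of $\U^c$ in \cite{LLM}, but it cannot be dropped here. For concave $f$ it is necessary and sufficient for Theorem \ref{thm:I} (see Proposition \ref{prop:sharp}). When it fails a different parametrization is needed, and we leave this case open.

Our approach is to apply the Appell transform, which sends $t=-\infty$ to an initial time. This is classical for the heat equation \cite{W}, and was used for Burgers' equation in \cite{GS}. In our case it gives a heat equation with an absorption term that is weak inside the unit ball and very strong outside. The unit sphere therefore acts as a Dirichlet boundary, like the moving boundary in \cite{HNRR}. The measure $\nu[u]$ is an initial trace with a boundary part, of the kind studied in \cite{HIT}. Uniqueness follows from the sliding method \cite{BN}, combined with the continuity of the trace and an estimate at small amplitudes. Small-amplitude asymptotics of a different form also appear in \cite{GWZ}.

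Section 2 contains preliminaries. In section 3 we construct the trace. In section 4 we prove Theorems \ref{thm:I} and \ref{thm:III} and Corollary \ref{cor}. In section 5 we prove Theorem \ref{thm:II} and the sharpness of \eqref{Dini}.

\section{Preliminaries}
Let $\E$ be the set of entire solutions of \eqref{pN}, and $\E_*:=\E\setminus\{V\}$. By parabolic estimates $\E$ is bounded in $C^{2+\alpha,1+\alpha/2}(\overline\Omega\times\R)$. Hence it is compact, convergence in $\E$ takes place in $C^{2,1}_{loc}$, and $u/V$ extends continuously to $\partial\Omega$.

\subsection{Stability of $V$}
\begin{lem}\label{lem:hair}
Every $u\in\E$ satisfies $u\le V$. For $m,\varepsilon\in(0,1)$ there is $T=T(m,\varepsilon)$ such that, for all $u\in\E$ and $(x_0,t_0)\in\overline\Omega\times\R$,
$$
(u/V)(x_0,t_0)\ge m\quad\Longrightarrow\quad (u/V)(x_0,t)\ge1-\varepsilon\ \mbox{ for } t\ge t_0+T.
$$
If $u\in\E_*$, then $u/V<1$, and $(u/V)(x_0,t)\to0$ as $t\to-\infty$.
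\end{lem}

\begin{proof}
We treat the half space; the whole space is simpler (cf. \cite{AW}). The solution with initial value $1$ depends on $x_N$ only and decreases to $V$. Hence $u\le V$.

Every solution with nonzero initial data in $[0,1]$ tends to $V$ in $C^1_{loc}(\overline\Omega)$ (cf. \cite{BG}). Indeed, let $\varphi$ be the principal Dirichlet eigenfunction, with maximum $1$, of a ball $B_R$ with eigenvalue $1/2$. Then $\kappa\varphi$ is a strict subsolution for $0<\kappa\le\kappa_0$, if $\kappa_0$ is small. At time $1$ the solution lies above a translate of some $\kappa\varphi$, so its lower limit is at least a positive stationary solution $Z$. Raising $\kappa$ continuously and using the strong maximum principle, we get $Z\ge\kappa_0\varphi(\cdot-x)$ whenever $x_N>R$. So $Z\ge\kappa_0$ for $x_N>R$. Therefore $Z$ lies above a nonzero compactly supported subsolution of the one-dimensional problem, and $Z\ge V$.

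Now fix $R'$ with $V(R')>1-\varepsilon$. We may assume $t_0=0$ and $x_0=ye_N$. The solutions with $(u/V)(ye_N,0)\ge m$ for some $y\in[0,R']$ form a compact set of positive solutions. At time $0$ they lie above one nonzero function, and the implication follows for $y\le R'$. If $y>R'$, then $u(\cdot,0)\ge mV(R')/2$ in a ball of fixed radius about $x_0$. We then compare with the Dirichlet problem in $\{x_N>y-R'\}$, whose solution tends to $V(R')$ at $x_0$.

If $u\in\E_*$, then $u/V<1$ by the strong maximum principle and the Hopf lemma. The last assertion now follows from the implication.
\end{proof}

\begin{lem}\label{lem:top}
There is $\varepsilon_0\in(0,1)$ with the following property. If $u_1,u_2\in\E$ and $u_2\ge V-\varepsilon_0$ on $\{u_1>u_2\}$, then $u_1\le u_2$.
\end{lem}

\begin{proof}
Put $\psi=1/|f'(1)|$ in the whole space, and
$$
\psi=V'(x_N)\Big(1+\int_0^{x_N}\frac{1-V}{(V')^2}\Big)
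$$
in the half space. Then $-\Delta\psi-f'(V)\psi=1$. By l'H\^opital's rule $\psi\to1/|f'(1)|$ as $x_N\to\infty$, so $\psi$ lies between two positive constants. Let $b=1/(2\sup\psi)$. For $\varepsilon_0$ small, $z=(u_1-u_2)_+$ satisfies $z_t\le\Delta z+(f'(V)+b)z$, and $e^{-bt}\psi$ is a supersolution of this equation. Hence $z(\cdot,t)\le Ce^{-b(t-t_0)}$ for all $t_0<t$, and $z\equiv0$.
\end{proof}

\subsection{Removing the boundary}
If $\Omega=\R^N$, put $d=N$, $\Pi(X)=X$ and $\bar\rho\equiv1$. If $\Omega=\R^N_+$, put $d=N+2$, write $X=(x',X'')\in\R^{N-1}\times\R^3$, and put $\Pi(X)=(x',|X''|)$ and $\bar\rho(X)=|X''|$. The \emph{lifts} of $u\in\E$ and of $V$ are the bounded continuous functions
$$
v(X,t):=u(\Pi X,t)/\bar\rho(X),\qquad \bar v(X):=V(\Pi X)/\bar\rho(X).
$$
Note that $\bar v$ is comparable to $1/(1+\bar\rho)$. We have $v_t=\Delta v+(1-g(\bar\rho v))v$ in $\R^d\times\R$ in the sense of distributions, since the set $\{X''=0\}$ has codimension $3$ and is removable.

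For $P=(X_0,t_0)$ we recenter $v$ by
$$
v^P(X,t):=v(X_0+X,t_0+t)/\bar v(X_0),\qquad \rho^P(X):=\bar v(X_0)\bar\rho(X_0+X).
$$
Then $v^P(0,0)=(u/V)(\Pi X_0,t_0)$. For a constant $C_0$ independent of $u$ and $P$, the pair $(w,\rho)=(v^P,\rho^P)$ satisfies
\begin{equation}\label{class}
\left\{\begin{array}{l}
w_t=\Delta w+(1-g(\rho w))w\quad\mbox{in }\R^d\times\R,\\
0\le w\le C_0(1+|X|),\quad \rho\ge0,\quad\rho w\le1,\quad \rho(0)\le1,\quad {\rm Lip}\,\rho\le C_0.
\end{array}\right.
\end{equation}
Let $\K$ be the set of all continuous $w$ satisfying \eqref{class} for some $\rho$. Since $0\le g\le1$, parabolic $L^p$ estimates show that $\K$ is compact for locally uniform convergence. Its elements are strong solutions and obey the parabolic Harnack inequality. If one of them vanishes at a point, it vanishes identically.

\section{The Trace of an Entire Solution}
In this section constants depend only on $f$, $d$ and $C_0$. Let $B$ be the unit ball of $\R^d$ and $G_\tau(\xi)=(4\pi\tau)^{-d/2}e^{-|\xi|^2/4\tau}$. We write
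$$
s=\frac1{4\tau},\qquad p=1-|\xi|^2,\qquad \sigma=1-|\xi|,
$$
so that $\sigma\le p\le2\sigma$ in $B$. The Appell transform of $w$ is
$$
W(\xi,\tau):=(s/\pi)^{d/2}e^{sp}\,w(2s\xi,-s),\qquad \xi\in\R^d,\ \tau>0.
$$
If the measures $p\,W(\xi,\tau)\,d\xi$ converge in $\M(\overline B)$ as $\tau\to0$, we denote the limit by $\tr w$. For $w\in\K$ a direct computation gives
\begin{equation}\label{W}
W_\tau-\Delta W=-qW,\qquad q:=4s^2g(\rho w)\in[0,4s^2],
\end{equation}
where $\rho w$ is evaluated at $(2s\xi,-s)$. For $s\ge1/2$, \eqref{class} implies
\begin{equation}\label{crude}
W\le Cs^{1+d/2}(1+|\xi|)e^{sp}\ \mbox{ in }\R^d,\qquad \rho w\le Cse^{-s\sigma}W\ \mbox{ in }B.
\end{equation}

\subsection{A polynomial bound}
\begin{lem}\label{lem:poly}
There are $m_0\in(0,1)$ and $K,C>0$ such that every $w$ in $\K_0:=\{w\in\K:w(0,0)\le m_0\}$ satisfies
$$
\|W(\cdot,\tau)\|_{L^\infty}+\|W(\cdot,\tau)\|_{L^1}\le C\tau^{-K}\quad\mbox{for }\tau\le1/8.
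$$
\end{lem}

\begin{proof}
We use an expanding barrier of Krylov--Safonov type. Since $\omega$ is nonincreasing, \eqref{Dini} gives $A_0:=16\sup z^2\omega(z)<\infty$. Fix $k>0$ so large that
\begin{equation}\label{k}
-(k/2-A_0)b^2+(14+4d)b-8\le0\quad\mbox{for all }b\in[0,1].
\end{equation}
Let $\tau_0\le1/8$, $s_0=1/(4\tau_0)$ and $\sigma_0=1-|\xi_0|$. By \eqref{crude} it suffices to bound $W(\xi_0,\tau_0)$ by a power of $s_0$ when
\begin{equation}\label{deep}
s_0\sigma_0\ge8(k+1)\log s_0.
\end{equation}
For $r:=\sqrt{\tau-\tau_0}\in[\tau_0,1/2]$ define
$$
y:=\frac{\xi-(1-2r)\xi_0}{r},\qquad b:=(1-|y|^2)_+,\qquad \underline W:=\kappa r^{-k}b^2,
$$
where $\kappa>0$ will be small. On $\{b>0\}$ we have
$$
\underline W_\tau-\Delta\underline W=\kappa r^{-k-2}\Big[-\frac k2b^2+2b\,y\cdot(y-2\xi_0)+(8+4d)b-8\Big]\le-A_0r^{-2}\underline W
$$
by \eqref{k}. There we also have $\sigma\ge(1-2r)\sigma_0+r\ge\max\{r,\sigma_0/2\}$.

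The quantity $sr^{-k}e^{-s\sigma/2}$ is bounded on $\{b>0\}$. Indeed, if $\tau\ge2\tau_0$, then $\sigma\ge r\ge(8s)^{-1/2}$. If $\tau\le2\tau_0$, then $sr^{-k}\le4^ks_0^{k+1}$ and $s\sigma/2\ge s_0\sigma_0/8$, so \eqref{deep} applies. By \eqref{crude} we can therefore fix $\kappa$ so that $\rho w\le e^{-s\sigma/2}$ wherever $W<\underline W$. At such points
$$
q\le4s^2\omega(s\sigma/2)\le A_0\sigma^{-2}\le A_0r^{-2}.
$$
Hence $(\underline W-W)_+$ is a subsolution of the heat equation.

Suppose that $W\ge\underline W$ at the initial time $\tau_0+\tau_0^2$. Then $W(0,\tau_0+1/4)\ge\kappa$, and the Harnack inequality for $w$ gives $w(0,0)\ge\kappa/C$. This is impossible if $m_0<\kappa/C$. So $W(\xi,\tau_0+\tau_0^2)<\kappa\tau_0^{-k}$ for some $\xi$ with $|\xi-\xi_0|\le3\tau_0$. Since $q\le\tau_0^{-2}$ for $\tau\ge\tau_0/2$, the Harnack inequality at scale $\tau_0$ yields $W(\xi_0,\tau_0)\le C\tau_0^{-k}$.
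\end{proof}

\subsection{Existence and continuity of the trace}
\begin{prop}\label{prop:trace}
Every $w\in\K_0$ has a trace, and the following hold.
\begin{itemize}
\item[(i)] The map $\tr:\K_0\to\M(\overline B)$ is continuous and bounded.
\item[(ii)] If $\tr w=0$, then $w\equiv0$. There is $c_0>0$ such that $|\tr w|\ge c_0$ whenever $w(0,0)=m_0$.
\item[(iii)] For any $(X_0,T)$, the function $w(\cdot+X_0,\cdot+T)$ has the trace $e^{\xi\cdot X_0+(1+|\xi|^2)T}\tr w$.
\end{itemize}
\end{prop}

\begin{proof}
Throughout, $\tau$ is small and $\ell:=\tau^{9/10}$. By Lemma \ref{lem:poly} and \eqref{crude},
\begin{equation}\label{inout}
q\le\tau^{-2}\omega(\sigma/8\tau)\ \mbox{ if }\sigma\ge\ell,\qquad W\le C\tau^2e^{-|\xi|}\ \mbox{ if }\sigma\le-\ell.
\end{equation}
Define
$$
I(\tau):=\int_BpW\,d\xi,\qquad J(\tau):=\sqrt\tau\int_{\R^d}W\,d\xi,\qquad S(\sigma,\tau):=\int_{|\xi|=1-\sigma}W\,dS.
$$

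\emph{Step 1. Estimates near the sphere.} On the boundary of the ball $B_{1+\ell}$ we have $W\le C\tau^2$ during the time interval $[\tau/2,\tau]$. Let $\xi\in B_{1+\ell}$. The Dirichlet heat kernel of this ball is at most that of the tangent half space nearest to $\xi$, which at time $h$ equals
\begin{equation}\label{half}
G_h(\xi-\xi')\big(1-e^{-\gamma\gamma'/h}\big).
\end{equation}
Here $\gamma=\sigma+\ell$ and $\gamma'\le\gamma+|\xi-\xi'|$ are the distances from $\xi$ and $\xi'$ to the hyperplane. For $h=\tau/2$, \eqref{half} is at most $C\gamma\tau^{-1/2}G_\tau(\xi-\xi')$. The integral of $G_\tau$ over any sphere is at most $C\tau^{-1/2}$. Since $W$ is a subsolution of the heat equation, we obtain
\begin{equation}\label{shell}
S(\sigma,\tau)\le C(\sigma+\ell)\tau^{-3/2}J(\tau/2)+C\tau^2,\qquad -\ell\le\sigma\le\sqrt\tau.
\end{equation}
Split $\R^d$ at $\sigma=-\ell$ and $\sigma=\vartheta\sqrt\tau$, where $\vartheta\in(0,1)$ and $\ell\le\vartheta\sqrt\tau$. This gives $J(\tau)\le I(\tau)/\vartheta+C\vartheta^2J(\tau/2)+C\tau^2$. Fixing $\vartheta$ small, we get
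\begin{equation}\label{J}
J(\tau)\le CI(\tau)+2^{-K-1}J(\tau/2)+C\tau^2.
\end{equation}
Next put
$$
a(\tau):=\tau^{-4/5}+\tau^{-1/2}\int_0^{\tau^{-1/2}}z^2\omega(z/8)\,dz+\tau^{-2}\omega(\tau^{-1/2}/8),\qquad A(\tau):=\int_0^\tau a.
$$
By \eqref{Dini} and Fubini's theorem, $a$ is integrable near $0$, so $A(0+)=0$. We use \eqref{shell}, together with $q\le\tau^{-2}$ for $\sigma<\ell$ and \eqref{inout} for $\sigma\ge\ell$, to find
\begin{equation}\label{layer}
S(0,\tau)+\int_{0<\sigma<\sqrt\tau}\sigma qW\,d\xi\le Ca(\tau)\big(1+J(\tau/2)\big),\qquad q\le a(\tau)\ \mbox{ if }\sigma\ge\sqrt\tau.
\end{equation}

\emph{Step 2. $I$ and $J$ are bounded.} If $\zeta(\xi,\tau)$ is of class $C^{2,1}$ on $\overline B$ and vanishes on $\partial B$, then
\begin{equation}\label{Green}
\frac d{d\tau}\int_B\zeta W=\int_B(\zeta_\tau+\Delta\zeta)W-\int_{\partial B}W\partial_n\zeta-\int_B\zeta qW.
\end{equation}
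Taking $\zeta=p\varphi$ with $\varphi\in C^2(\overline B)$, we deduce from \eqref{layer} that
\begin{equation}\label{deriv}
\Big|\frac d{d\tau}\int_Bp\varphi W\Big|\le C\|\varphi\|_{C^2}\,a(\tau)\big(1+I(\tau)+J(\tau)+J(\tau/2)\big).
\end{equation}
Let $0<\tau_*\le\tau_1$ with $\tau_1$ small, and put $\chi(\tau):=\min\{1,\tau/\tau_*\}^K$. The suprema $I^*$ of $\chi I$ and $J^*$ of $\chi J$ over $(0,\tau_1]$ are finite by Lemma \ref{lem:poly}. Since $\chi(\tau)\le2^K\chi(\tau/2)$, \eqref{J} gives $J^*\le C(1+I^*)$. Integrating \eqref{deriv} with $\varphi=1$ over $[\tau,\tau_1]$, and using that $\chi$ is nondecreasing, we get
$$
I^*\le I(\tau_1)+CA(\tau_1)(1+I^*+J^*).
$$
We fix $\tau_1$ so small that the terms $I^*$ and $J^*$ on the right are absorbed. Then $I^*+J^*\le C$ independently of $\tau_*$. Hence $I+J\le C$ on $(0,\tau_1]$.

Now \eqref{deriv} shows that $\int_Bp\varphi W$ converges as $\tau\to0$, uniformly for $w\in\K_0$. For fixed $\tau$ this integral is continuous in $w$. This proves the existence of the trace and (i).

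\emph{Step 3. Proof of {\rm(ii)}.} Suppose $I(0+)=0$. Let $\bar I(\tau)$ and $\bar J(\tau)$ be the suprema of $I$ and $J$ over $(0,\tau]$. By \eqref{Green} with $\zeta=p$ and \eqref{shell},
$$
I'\le2S(0,\tau)\le C\tau^{-3/5}\bar J+C\tau^2.
$$
So $\bar I\le C\tau^{2/5}\bar J+C\tau^2$, while \eqref{J} gives $\bar J\le C\bar I+C\tau^2$. Thus $\bar J\le C\tau^2$ for small $\tau$, and $\int W\,d\xi\to0$ as $\tau\to0$. But $\int W\,d\xi$ is nonincreasing in $\tau$, so $w\equiv0$. The existence of $c_0$ follows from (i) and compactness.

\emph{Step 4. Proof of {\rm(iii)}.} Let $\widetilde W$ be the transform of the translate. Put $s'=s-T$ and $2s'\xi'=2s\xi+X_0$. For $|\xi|\le2$ we have $\xi'=\xi+O(1/s)$ and
$$
\widetilde W(\xi,1/4s)\,d\xi=(1+O(1/s))\,e^{\xi'\cdot X_0+(1+|\xi'|^2)T}\,W(\xi',1/4s')\,d\xi'.
$$
Test this with the Lipschitz function $p_+\varphi$, where $\varphi$ is smooth. Replacing $(p_+\varphi)(\xi)$ by $(p_+\varphi)(\xi')$ costs $O(1/s)\int W=O(s^{-1/2})$, since $J$ is bounded.
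\end{proof}

Let $u\in\E_*$. By Lemma \ref{lem:hair}, $v^{(0,t_0)}\in\K_0$ for $t_0\ll-1$. Hence $v$ and all $v^P$ have traces, and
\begin{equation}\label{equiv}
\tr v^P=\bar v(X_0)^{-1}e^{\xi\cdot X_0+(1+|\xi|^2)t_0}\tr v .
\end{equation}
Polar coordinates in $X''$ show that the limit \eqref{traceN} exists and is the image of $\tr v$ under $\Pi$. In the half space $\tr v$ is invariant under rotations of the last three variables. Taking the image under $\Pi$ identifies such measures with $\M(\Lambda)$, preserving order and topology. The translation formulas in Theorems \ref{thm:I} and \ref{thm:III} follow from Proposition \ref{prop:trace} (iii).

\begin{lem}\label{lem:compact}
Let $w_n=v_n^{P_n}$, where $v_n$ is the lift of $u_n\in\E_*$. Assume that either $\sup|\tr w_n|<\infty$ or $\sup w_n(0,0)<1$. Then there is $T$ such that $w_n(\cdot,\cdot-T)\in\K_0$ for all $n$. Consequently, along a subsequence, $w_n\to w\in\K$ with $w(0,-T)\le m_0$, and $\tr w_n\to\tr w$.
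\end{lem}

\begin{proof}
In the second case $T$ is given by Lemma \ref{lem:hair}. In the first case choose $T\ge0$ with $\sup|\tr w_n|<c_0e^T$. If $w_n(0,-T)>m_0$, then $w_n(0,-T')=m_0$ for some $T'>T$, and so $c_0\le e^{-T'}|\tr w_n|$, a contradiction. The rest follows from Proposition \ref{prop:trace}.
\end{proof}

\subsection{Small amplitudes}
\begin{lem}\label{lem:small}
For each $\theta>0$ there is $s_\theta>0$ with the following property. If $w_1,w_2\in\K_0$ satisfy
$$
\max\{w_1(0,0),w_2(0,0)\}=m_0,\qquad e^\theta\tr w_1\le\tr w_2,
$$
then $w_1(0,-s)\le w_2(0,-s)$ for all $s\ge s_\theta$.
\end{lem}

\begin{proof}
Let $\Gamma_h(\xi)$ be the Dirichlet heat kernel of $B$ with pole at $0$. Fix a small $h>0$ and put $\beta:=h^{-1}G_h(e)$, where $|e|=1$. We need two bounds on $\Gamma$.

Since $G_h(e)$ increases for small $h$, the maximum principle gives
\begin{equation}\label{low}
\Gamma_h\ge G_h-G_h(e)=G_h(e)(e^{p/4h}-1)\ge\beta p/4\quad\mbox{in }B.
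\end{equation}
Next, for $0<\tau<h$ and $0\le\sigma\le\sqrt\tau$, the half space bound \eqref{half} gives
\begin{equation}\label{up}
\Gamma_{h-\tau}(\xi)\le\frac\sigma{h-\tau}\,G_{h-\tau}\big((1-\sqrt\tau)e\big)\le C\beta\sigma.
\end{equation}
For $\tau\le h/2$ the last inequality follows from $(1-\sqrt\tau)^2/(h-\tau)\ge1/h-1$, which is equivalent to $(\sqrt\tau-h)^2\ge0$. For $\tau\ge h/2$ it follows from $1-\sqrt\tau\ge0.9$ and $h-\tau\le h/2$.

For $w\in\K_0$ let $Y(\tau):=\int_B\Gamma_{h-\tau}W(\cdot,\tau)\,d\xi$. Then $Y(h-)=W(0,h)$. Since $\Gamma_h/p$ is continuous on $\overline B\times(0,\infty)$, we have $Y(0+)=\int(\Gamma_h/p)\,d\tr w$. By \eqref{Green}, \eqref{layer}, \eqref{up} and the boundedness of $J$, we have $|Y'|\le Ca(\tau)(\beta+Y)$. Hence
$$
|W(0,h)-Y(0+)|\le CA(h)\big(\beta+Y(0+)\big).
$$
Apply this to $w_1$ and $w_2$. We have $Y_1(0+)\le e^{-\theta}Y_2(0+)$. One of the two traces has mass at least $c_0$, so $|\tr w_2|\ge c_0$, and $Y_2(0+)\ge c_0\beta/4$ by \eqref{low}. Therefore
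$$
W_1(0,h)\le\big(e^{-\theta}+CA(h)\big)Y_2(0+),\qquad W_2(0,h)\ge\big(1-CA(h)\big)Y_2(0+).
$$
This proves the lemma, because $A(0+)=0$.
\end{proof}

\section{Classification of Entire Solutions}
\subsection{Comparison}
\begin{prop}\label{prop:comp}
If $u_1,u_2\in\E_*$ and $\nu[u_1]\le\nu[u_2]$, then $u_1\le u_2$.
\end{prop}

\begin{proof}
Write $u_2^\theta:=u_2(\cdot,\cdot+\theta)$ for $\theta>0$. By \eqref{equiv}, if $u_1$ and $u_2^\theta$ are recentered at the same point, the resulting functions satisfy
\begin{equation}\label{gap}
e^\theta\tr w_1\le\tr w_2.
\end{equation}

\emph{Step 1. For each $\theta_0>0$ there is $m_1\in(0,m_0)$ such that, for all $\theta\ge\theta_0$, we have $u_1\le u_2^\theta$ wherever $u_1\le m_1V$.} By the compactness of $\K$, we can choose $m_1$ so that $w\in\K$ and $w(0,0)\le m_1$ imply $w(0,t)<m_0$ for $0\le t\le s_{\theta_0}$. Suppose that $u_2^\theta<u_1\le m_1V$ at $(x,t)$. By Lemma \ref{lem:hair} there is a first time $t_0>t$ at which $\max\{u_1,u_2^\theta\}(x,t_0)=m_0V(x)$, and $t_0-t>s_{\theta_0}$. Recenter at $(X_0,t_0)$ with $\Pi X_0=x$. Lemma \ref{lem:small} gives $u_1(x,t)\le u_2^\theta(x,t)$, a contradiction.

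\emph{Step 2. $u_1\le u_2^\theta$ for all large $\theta$.} Take $m_1$ corresponding to $\theta_0=1$, and let $\theta\ge1+T(m_1,\varepsilon_0)$. If $u_1>u_2^\theta$ at $(x,t)$, then $u_1>m_1V$ there. So $u_1(x,t')=m_1V(x)$ for some $t'<t$, and Step 1 gives $u_2(x,t'+1)\ge m_1V(x)$. By Lemma \ref{lem:hair}, $u_2^\theta(x,t)\ge V(x)-\varepsilon_0$. The claim follows from Lemma \ref{lem:top}.

\emph{Step 3. Sliding.} Let $\theta^*$ be the infimum of all $\theta>0$ such that $u_1\le u_2^{\theta'}$ for every $\theta'\ge\theta$. Then $u_1\le u_2^{\theta^*}$, and we must show that $\theta^*=0$. Otherwise there are $\theta_n\uparrow\theta^*$ for which $u_1\le u_2^{\theta_n}$ fails. By Lemma \ref{lem:top} there are points $(x_n,t_n)$ at which
$$
u_2^{\theta_n}<u_1,\qquad u_2^{\theta_n}<V-\varepsilon_0.
$$
In particular $V(x_n)>\varepsilon_0$. Take $m_1$ corresponding to $\theta^*/2$. Since $\partial_tu_2$ is bounded, for large $n$ we have at these points
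$$
m_1\le\frac{u_1}V\le\frac{u_2^{\theta^*}}V\le1-\frac{\varepsilon_0}2,\qquad \frac{u_2^{\theta^*}-u_1}{V}\to0.
$$
Recenter $u_1$ and $u_2^{\theta^*}$ at these points and apply Lemma \ref{lem:compact}. Along a subsequence we obtain limits $w_1\le w_2$, which satisfy \eqref{class} with the same $\rho$, and $w_1(0,0)=w_2(0,0)\ge m_1$. As $f$ is Lipschitz, $w_2-w_1$ solves a linear equation with bounded coefficient. So $w_1\equiv w_2$ by the strong maximum principle and forward uniqueness. The traces converge, so \eqref{gap} holds for the limits with $\theta=\theta^*>0$. Hence $\tr w_1=0$. Proposition \ref{prop:trace} (ii), applied to a time translate, gives $w_1\equiv0$, a contradiction.
\end{proof}

\subsection{Existence}
\begin{lem}\label{lem:exist}
Let $\nu\in\M(\Lambda)$ have compact support in $\{|\xi|<1\}$. Then $\nu=\nu[u]$ for some $u\in\E_*$. In the half space, $u$ is nondecreasing in $x_N$.
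\end{lem}

\begin{proof}
Identify $\nu$ with the corresponding measure on $\overline B$, and put
$$
\mu:=\nu/p,\qquad L(X,t):=\int e^{\xi\cdot X+(1+|\xi|^2)t}\,d\mu(\xi).
$$
As a function on $\Omega\times\R$, $\bar\rho L$ solves $u_t=\Delta u+u$ with the boundary condition. In the half space it is a superposition of the functions $e^{\xi'\cdot x'+(1+|\xi|^2)t}\sinh(\xi_Nx_N)/\xi_N$, which increase in $x_N$. Thus $\min\{\bar\rho L,V\}$ is a supersolution of \eqref{pN}. Let $u_n$ be the solution for $t\ge-n$ which equals it at $t=-n$. Then $u_n$ decreases to an entire solution $u\le\bar\rho L$, so $u\in\E_*$. Monotonicity in $x_N$ is inherited from the data by the comparison principle.

The Appell transform of $L$ is $G_\tau*\mu$. Choose $r<1$ with $\supp\mu\subset B_r$. There is $b>0$ such that, for large $s$,
$$
L\le\bar v\ \mbox{ and }\ \bar\rho L\le e^{-bs}\ \mbox{ at }(2s\xi,-s)\mbox{ if }|\xi|\le r,\qquad\int_{|\xi|>r}G_\tau*\mu\le e^{-bs}.
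$$
Let $W_n\le G_\tau*\mu$ be the transform of the lift of $u_n$. Integrating \eqref{W} from the time $1/(4n)$, and using $4s^2d\tau=-ds$, we obtain
$$
\int_{\R^d}\big(G_\tau*\mu-W_n(\cdot,\tau)\big)\le e^{-bn}+\int_s^n\big(|\mu|\,\omega(bs')+e^{-bs'}\big)\,ds'.
$$
Letting $n\to\infty$ and then $s\to\infty$, we find $\tr v=p\mu=\nu$.
\end{proof}

\noindent{\it Proof of Theorems \ref{thm:I} and \ref{thm:III}.}
Theorem \ref{thm:I} is the case $\Omega=\R^1_+$. The existence of the trace and the translation formulas were proved in section 3. Proposition \ref{prop:comp} gives injectivity and one implication in (ii). The other implication is clear from \eqref{traceN}.

We now use Lemma \ref{lem:compact} with $P_n=(0,0)$. If $u_n\to u$ in $\E_*$, then $\sup w_n(0,0)<1$, so $\nu[u_n]\to\nu[u]$. Conversely, if $\nu[u_n]\to\nu$, then every limit point of $\{u_n\}$ belongs to $\E_*$ and has the trace $\nu$. The measures in Lemma \ref{lem:exist} are dense in $\M(\Lambda)$, so the trace map is onto. By injectivity, its inverse is continuous. Finally, if $|\nu_n|\to\infty$, then $u_{\nu_n}$ has no limit point in $\E_*$, and so it tends to $V$. \hfill$\Box$

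\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
(i). Put $\Phi_\xi(m):=u_{m\delta_\xi}(0,0)$, which increases from $0$ to $1$. The translation formulas give
\begin{equation}\label{dirac}
u_{m\delta_\xi}(x,t)=\Phi_\xi\big(me^{\xi\cdot x+(1+|\xi|^2)t}\big).
\end{equation}
For $\xi\ne0$ this is a planar wave of speed $|\xi|+1/|\xi|$, and for $\xi=0$ it is a translate of $\eta$. A measure lies above all $m_i\delta_{\xi_i}$ exactly when it lies above their sum, which gives the second assertion. The third holds because finitely supported measures are dense.

(ii). The solution $u_\nu$ has the form $\Psi(x+cte_1)$ if and only if $e^{(1+|\xi|^2-c\xi_1)T}\nu=\nu$ for all $T$. For $c=2$ this forces $\nu=m\delta_{e_1}$, and changing $m>0$ amounts to a translation in $x_1$. \hfill$\Box$

\section{Properties of Entire Solutions on the Half Line}
Now $\Omega=(0,\infty)$ and $d=3$. Fix a unit vector $e\in\R^3$. For $u=u_\nu$ and $P=(xe,t)$, \eqref{equiv} gives
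\begin{equation}\label{mass}
|\tr v^P|=H(x,t)/V(x),
\end{equation}
since the mean of $e^{x\,\xi\cdot e}$ over the sphere $|\xi|=r$ is $\sinh(rx)/(rx)$.

\subsection{Proof of Theorem \ref{thm:II}}
(i). Theorem \ref{thm:I} (ii), (iii) give $u_t\ge0$. Lemma \ref{lem:exist} and approximation give $u_x\ge0$. Both inequalities are strict by the strong maximum principle. Since $H(\infty,t)=\infty$, \eqref{mass} and Lemma \ref{lem:compact} show that $u(\infty,t)=1$. By Lemma \ref{lem:hair}, $u\to V$ pointwise as $t\to\infty$, and monotonicity in $x$ makes the convergence uniform.

(ii). Let $\Phi_\lambda$ be the function $\Phi_{\lambda e}$ in \eqref{dirac} for $\R^3$. It has the stated form by the uniqueness of $\phi^c$ and $\eta$. Take $t_n\to-\infty$ and $x_n>0$ with $H(x_n,t_n)\to m\in[0,\infty]$. It suffices to show that $u(x_n,t_n)\to\Phi_\lambda(m)$ along a subsequence, where $\Phi_\lambda(0)=0$ and $\Phi_\lambda(\infty)=1$.

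If $x_n$ is bounded, then $m=0$ and $u(x_n,t_n)\to0$. So let $x_n\to\infty$, and put $P_n=(x_ne,t_n)$. If $m=\infty$, then $u(x_n,t_n)\to1$ by \eqref{mass} and Lemma \ref{lem:compact}. If $m<\infty$, we claim that
\begin{equation}\label{conc}
\tr v^{P_n}\to m\delta_{\lambda e}.
\end{equation}
This is clear if $\lambda=0$. Let $\lambda>0$ and $0<r_0<\lambda$. Since $\nu([r_0,\lambda])>0$, we have $H(x,t)\ge C(r_0)^{-1}e^{r_0x+(1+\lambda^2)t}$ for $x\ge1$, $t\le0$. Letting $r_0\uparrow\lambda$, we get $\limsup x_n/|t_n|\le c$. For $0\le r\le r_0$,
$$
rc-1-r^2=-(\lambda-r)(1/\lambda-r)\le-(\lambda-r_0)^2.
$$
As $\sinh(rx)/r\le xe^{rx}$, the mass that $\tr v^{P_n}$ gives to $\{|\xi|\le r_0\}$ tends to $0$. On the spheres $|\xi|=r\in[r_0,\lambda]$, the factor $e^{x_n\xi\cdot e}$ concentrates the mass at $re$, uniformly in $r$. This proves \eqref{conc}.

Since $\rho^{P_n}\to1$ locally uniformly, every limit of $v^{P_n}$ is an entire solution in $\R^3$. By Lemma \ref{lem:compact} its trace is $m\delta_{\lambda e}$. Theorem \ref{thm:III} and \eqref{dirac} now give
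$$
u(x_n+x,t_n+t)\to\Phi_\lambda\big(me^{\lambda x+(1+\lambda^2)t}\big)\quad\mbox{in }C^{2,1}_{loc}(\R\times\R).
$$
This proves \eqref{past}. If the points $(x_n,t_n)$ lie on a level set of $u$, then $0<m<\infty$. Hence the velocity $-u_t/u_x$ of the level set tends to $-c$.

(iii). By \eqref{dirac}, a translate of $\phi^c(x+ct)$ is a solution on the whole line with trace $m\delta_\lambda$. Since $\U^c$ lies below it for $t\ll-1$, \eqref{traceN} gives $\nu[\U^c]\le2\lambda m\delta_\lambda$. The trace is nonzero, and time translations produce all positive multiples of $\delta_\lambda$.

If $u$ is concave in $x$, then $v(X,t)\le v(0,t)$, and so $W(\xi,\tau)\le e^{-s|\xi|^2}W(0,\tau)$. After a time translation, Lemma \ref{lem:poly} gives $W(0,\tau)\le C\tau^{-K}$. Hence the trace is carried by $\{0\}$. \hfill$\Box$

\subsection{Sharpness of the Dini condition}
\begin{prop}\label{prop:sharp}
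Let $f$ be concave and satisfy \eqref{KPP}, but not \eqref{Dini}. Then \eqref{p} has an entire solution $u\not\equiv V$ for which the total mass of \eqref{trace1} tends to infinity.
\end{prop}

\begin{proof}
Now $g$ is nondecreasing, so $\omega(z)=g(e^{-z})$. Let $\phi$ be the wave of speed $2$ and put $y(z):=e^z\phi(-z)$. Then $y''=g(\phi(-z))y$. So $y$ is convex, increasing, and of subexponential growth. In particular $y(z)\ge bz$ for $z\ge1$, with some $b\in(0,1)$. Hence
$$
y'(\infty)\ge\int_1^\infty g(be^{-z})\,bz\,dz=\infty,\qquad\mbox{and so}\quad y(z)/z\to\infty.
$$
Moreover $\phi(2t)\le Ce^{3t/2}$ for $t\le0$. We use the barriers of \cite{LLM}, with $f(u):=u$ for $u<0$. Since $f'\le1$, the functions $\phi(x+2t)-Ce^{3t/2}$ and $\phi(x+2t)$ are a subsolution and a supersolution of \eqref{p} for $t\le0$. So there is an entire solution $u\not\equiv V$ between them. For $1-\xi\in[s^{-1/2},2s^{-1/2}]$ we have
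$$
e^{s(1-\xi^2)}u(2s\xi,-s)\ge e^{-4}y(2\sqrt s)-Ce^{-s/2}.
$$
Therefore, for large $s$, the mass of \eqref{trace1} is at least a positive multiple of $y(2\sqrt s)/\sqrt s$, which tends to infinity.
\end{proof}

\end{document}
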